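\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[Intrinsic approximation by polytopes]
{Intrinsic approximation of convex hypersurfaces by polytopes in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how accurately the geodesic distances of a smooth, positively
curved, closed convex hypersurface in $\R^{n+1}$, $n\geq 2$, can be
reproduced on the boundary of a convex polytope with $N$ vertices or
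$N$ facets. The error is measured by the Gromov--Hausdorff distance.

The classical constructions give the rate $N^{-2/n}$. We prove that the
optimal exponent is $5/(2n)$: the least error lies between
$cN^{-5/(2n)}$ and $CN^{-5/(2n)}\sqrt{\log N}$. We also prove that the
improvement requires the polytope to cross the hypersurface. Among
inscribed or circumscribed polytopes, $N^{-2/n}$ cannot be improved.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the approximation of a convex body
$K\subset\R^{n+1}$ by convex polytopes $P$, when $\partial K$ and
$\partial P$ are compared only through distances measured along them.
Let $\delta(P)$ denote the Gromov--Hausdorff distance between these two
length spaces.

A polytope with $N$ facets of comparable size has mesh width
$w\sim N^{-1/n}$. Its facets are flat while $\partial K$ is curved, so
any identification of the two boundaries distorts lengths within a
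facet by a relative amount of order at least $w^2$. This suggests an
error $\delta(P)\sim w^2$. However, the distortions may have either sign
and may cancel along a geodesic, which meets about $1/w$ facets. We show
that they can be made to cancel along all geodesics at once, with a gain
of $\sqrt w$ up to a logarithm, and that no polytope gains more.

\subsection{Some background on approximation by polytopes}
Dudley \cite{D} and Bronshtein and Ivanov \cite{BI} proved that every
convex body in $\R^{n+1}$ is within Hausdorff distance $CN^{-2/n}$ of a
polytope with $N$ facets, respectively $N$ vertices, which may be taken
either inside or outside the body. For smooth bodies this order is
optimal. The same order governs the deviations of volume, surface area
and mean width; see \cite{G, Bo} and the recent survey \cite{H}. Ludwig,
Sch\"utt and Werner \cite{LSW} showed that a random polytope, rescaled
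so as to cross the boundary of a ball, approximates it better in volume
than any inscribed one in high dimensions. Their gain is in the
constant, and the exponent is unchanged.

Since nearest point projections onto convex sets do not increase length,
$\delta(P)$ is bounded by a multiple of the Hausdorff distance when the
latter is small (compare \cite[Lemma 10.2.7]{BBI}). Thus
$\delta(P)\leq CN^{-2/n}$ is attainable. This corresponds to the second
order accuracy of geodesic distances on meshes with vertices on the
surface, which is regarded in numerical geometry as a limitation of
polyhedral methods \cite{HBK}. We know of no better published bound for
$\delta(P)$, and of no published determination of its optimal exponent.

Gains of half a power of the mesh width are familiar in discrepancy
theory. They occur in the approximation of the ball by zonotopes, studied
by Bourgain and Lindenstrauss \cite{BL}, and for line segments on a
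checkerboard, studied by Kolountzakis \cite{Ko}. As in the latter work,
our upper bound is probabilistic and our lower bound comes from an $L^2$
estimate for line integrals.

\subsection{The set-up and notation}
Throughout, $n\geq 2$ and $K\subset\R^{n+1}$ is a convex body with
$\mathcal C^\infty$ boundary $S$, outer unit normal $\nu$, and positive
definite second fundamental form
$\Pi(a,b)=\langle \mathrm d\nu\, a,b\rangle$. We write $g$ for the
metric of $S$, $d$ for its geodesic distance, and $\rho_p=d(p,\cdot)$.
We fix $r>0$ such that $10r$ is less than the injectivity and convexity
radii of $S$, and such that $\langle\nu(x),\nu(y)\rangle\geq 1/2$
whenever $d(x,y)\leq r$.

Polytopes are convex and have nonempty interior. We write
$\Sigma=\partial P$, with length metric $d_\Sigma$ and with the metric
tensor $g_\Sigma$ on the facets, so that:
\begin{equation*}
\delta(P)=d_{GH}\big((S,d),(\Sigma,d_\Sigma)\big).
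\end{equation*}
A point of $\Sigma$ is \emph{regular} if it lies in the relative interior
of a facet. Area means $n$-dimensional measure and is denoted by
$|\cdot|$. Geodesic balls in $S$ are $B(x,s)$, and $B_s$ is the ball
of radius $s$ about the origin of $\R^n$. The positive constants $c,C$,
and those implied by $O(\cdot)$, depend only on $K$ unless we say
otherwise.

\subsection{Some previous results used in the proofs}
The space $\Sigma$ has nonnegative curvature in the sense of Alexandrov
\cite[Chapters 4 and 10]{BBI}. We use three consequences.
\begin{itemize}
\item[(A1)] If two shortest paths of lengths $a,b$ leave a point at angle
$\alpha$, the squared distance between their other endpoints is at most
$a^2+b^2-2ab\cos\alpha$.
\item[(A2)] The angles between three shortest paths leaving a point
satisfy the triangle inequality, and their sum is at most $2\pi$.
\item[(A3)] Along a unit speed shortest path $\gamma$, the function
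$d_\Sigma(y,\gamma(t))^2-t^2$ is concave. If $\gamma(t)\neq y$, the right
derivative of $d_\Sigma(y,\gamma(t))$ is $-\cos\alpha$, where $\alpha$
is the least angle between $\gamma$ and a shortest path to $y$.
\end{itemize}
We also use the following three theorems.
\begin{itemize}
\item[(R)] The rigidity estimate of Friesecke, James and M\"uller
\cite{FJM}. For each $F\in W^{1,2}(B_2,\R^n)$ there is $Q\in SO(n)$ with
$\|\nabla F-Q\|_{L^2}\leq C\|\dist(\nabla F,SO(n))\|_{L^2}$.
\item[(M)] Alexandrov's theorem \cite{A}; see also \cite[Chapter 2]{F}.
A convex function on a planar disc, whose Monge--Amp\`ere measure is at
least a positive multiple of Lebesgue measure, is strictly convex.
\item[(T)] The description of the ray transform by Stefanov and Uhlmann
\cite{SU}. On a small geodesic ball, let
$IE(\gamma)=\int_\gamma E(\gamma',\gamma')$, for a symmetric $2$-tensor
field $E$ and a maximal unit speed geodesic $\gamma$. With the Liouville
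measure on geodesics, $I$ is bounded on $L^2$. In the open ball, $I^*I$
is a classical pseudodifferential operator of order $-1$, whose principal
symbol at $(x,\xi)$ is a positive constant times:
\begin{equation}\label{symbol}
a\longmapsto |\xi|^{-1}\int_{\{|\tau|=1,\ \tau\perp\xi\}}
a(\tau,\tau)\,\tau\otimes\tau\dd\tau .
\end{equation}
\end{itemize}

\subsection{New results of this work}
Let $\delta_N$ be the infimum of $\delta(P)$ over polytopes with at most
$N$ vertices, or over those with at most $N$ facets. We prove in Theorems
\ref{lower} and \ref{upper} that, in either case and for all $N\geq n+2$:
\begin{equation}\label{main}
c\,N^{-\frac{5}{2n}}\leq\delta_N\leq C\,N^{-\frac{5}{2n}}\sqrt{\log N}.
\end{equation}
This determines the exponent in every dimension. We do not decide
whether the factor $\sqrt{\log N}$ can be removed in general.
In Theorem \ref{onesided} we show that if $P\subset K$ or $P\supset K$,
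then $\delta(P)\geq cN^{-2/n}$.

Both bounds in (\ref{main}) meet difficulties that are specific to
$n\geq3$. A polyhedral metric of nonnegative curvature is then in general
not the metric of a polytope, so the approximation has to be built in the
ambient space. Its mean strain is a tensor with $n(n+1)/2$ components,
and a normal displacement can cancel only a multiple of $\Pi$. We
therefore distribute the facets isotropically with respect to $\Pi$.
In the lower bound, the singular set of $\Sigma$ has dimension $n-2$, and
a bound on the number of vertices or facets does not directly provide
flat balls of radius $N^{-1/n}$. We use straight segments of that length
in their place, and detect them by means of (M).

Two further ideas are borrowed. The charts in Section \ref{seclem} are
the distance coordinates of Burago, Gromov and Perelman \cite{BGP}, for
which we need explicit error bounds. The use of (R) to linearize a strain
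on a small domain, so that the Riemann tensor appears as an obstruction
of second order in the small length, comes from non-Euclidean elasticity:
see Lewicka, Raoult and Ricciotti \cite{LRR} for plates, and Maor and
Shachar \cite{MS} for small balls.

\section{The comparison and tomography lemmas}\label{seclem}

Let $\ve>2\delta(P)$ be small. By \cite[Corollary 7.3.28]{BBI}, there is
a map $f:\Sigma\to S$, and for each $p\in S$ a point $\hat p\in\Sigma$,
such that:
\begin{equation*}
|d(f(x),f(y))-d_\Sigma(x,y)|\leq\ve,\qquad d(f(\hat p),p)\leq\ve .
\end{equation*}
The function $\hat\rho_p=d_\Sigma(\hat p,\cdot)$ then satisfies
$|\hat\rho_p-\rho_p\circ f|\leq2\ve$. We call $p$ \emph{admissible} for
$x\in\Sigma$ if $r\leq d(p,f(x))\leq3r$. In this case
$v_p\in T_{f(x)}S$ is the unit vector pointing to $p$, and
$p'=\exp_{f(x)}(-2rv_p)$ is the \emph{opposite} point.

\begin{lemma}\label{directions}
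\begin{itemize}
\item[(i)] Let $p$ be admissible for $x$, and let
$d_\Sigma(x,y)\leq\sqrt\ve$. Any shortest paths from $y$ to $\hat p$ and
to $\widehat{p'}$ form an angle of at least $\pi-C\sqrt\ve$.
\item[(ii)] For each regular $x$ there is a linear isometry
$J_x:T_{f(x)}S\to T_x\Sigma$ such that $|a-J_xv_p|\leq C\sqrt\ve$, for
every admissible $p$ and the initial unit vector $a$ of every shortest
path from $x$ to $\hat p$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\rho_p+\rho_{p'}-d(p,p')$ vanishes at $f(x)$ together with
its gradient, so it is $O(\ve)$ at $f(y)$. Hence
$\hat\rho_p(y)+\hat\rho_{p'}(y)-d_\Sigma(\hat p,\widehat{p'})\leq C\ve$.
By (A1), the angle $\alpha$ in (i) satisfies $1+\cos\alpha\leq C\ve$,
which proves (i).

For (ii), put $t=\sqrt\ve$ and fix an orthonormal basis $e_1,\dots,e_n$
of $T_{f(x)}S$. Let $y_i\in\Sigma$ be the point associated with
$\exp_{f(x)}(te_i)$. Let $t\eta_i\in T_x\Sigma$ be the initial velocity
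of a shortest path from $x$ to $y_i$, parametrized on $[0,1]$, so that
$|\eta_i|\leq2$. Taylor's formula on $S$, followed by (A1), gives:
\begin{equation*}
-t\langle v_p,e_i\rangle-C\ve\leq\hat\rho_p(y_i)-\hat\rho_p(x)
\leq-t\langle a,\eta_i\rangle+C\ve .
\end{equation*}
Thus $\langle a,\eta_i\rangle\leq\langle v_p,e_i\rangle+Ct$. By (i), the
directions from $x$ to $\widehat{p'}$ equal $-a+O(t)$, so the same
inequality for $p'$ yields
$\langle a,\eta_i\rangle\geq\langle v_p,e_i\rangle-Ct$.

The bounded linear map $\Lambda b=\sum_i\langle b,\eta_i\rangle e_i$
does not depend on $p$, and $\Lambda a=v_p+O(t)$. Every unit vector
occurs as $v_p$. Taking $v_p=e_1,\dots,e_n$ shows that $\Lambda$ has a
bounded inverse, whence $a=\Lambda^{-1}v_p+O(t)$. Since $|a|=1$, all
singular values of $\Lambda^{-1}$ are $1+O(t)$. We take for $J_x$ the
isometric factor in the polar decomposition of $\Lambda^{-1}$.
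\end{proof}

We next pull back $g_\Sigma$ to $S$. The resulting strain is of order
$\sqrt\ve$ pointwise, but along geodesics it is a derivative of a
function of order $\ve$, up to an error of order $\ve$.

\begin{lemma}\label{chart}
Let $r_1>0$ be sufficiently small in terms of $K$. For $o\in S$ and
small $\ve$, there is a bi-Lipschitz map $\Psi$ of $\Omega=B(o,r_1)$ onto
an open subset of $\Sigma$ containing $f^{-1}(B(o,r_1/2))$, such that
$d(f(\Psi(z)),z)\leq C\ve$ and the strain $E=\Psi^*g_\Sigma-g$ satisfies:
\begin{equation}\label{Ebound}
|E|\leq C\sqrt\ve\quad\mbox{a.e. in }\Omega .
\end{equation}
Moreover, if $d(p,o)=2r$, then the Lipschitz function
$D_p=\hat\rho_p\circ\Psi-\rho_p$ obeys:
\begin{equation}\label{eikonal}
|D_p|\leq C\ve,\qquad
\big|E(\nabla\rho_p,\nabla\rho_p)-2\langle\nabla D_p,\nabla\rho_p\rangle\big|
\leq C\ve\quad\mbox{a.e. in }\Omega .
\end{equation}
\end{lemma}

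\begin{proof}
{\bf 1.} Let $p_i=\exp_o(2re_i)$ for an orthonormal basis of $T_oS$.
For small $r_1$, the map $\Theta=(\rho_{p_1},\dots,\rho_{p_n})$ is a
chart on $B(o,20r_1)$, with uniform $\mathcal C^2$ bounds on it and on its
inverse. Put $\hat\Theta=(\hat\rho_{p_1},\dots,\hat\rho_{p_n})$. On the
closed ball $W\subset\Sigma$ of radius $2r_1$ about $\hat o$, the map
$\Phi=\Theta^{-1}\circ\hat\Theta$ is well defined and Lipschitz, and
$d(\Phi,f)\leq C\ve$. We claim that:
\begin{equation}\label{colip}
d(\Phi(x),\Phi(y))\geq c\,d_\Sigma(x,y)\qquad\mbox{for all }x,y\in W .
\end{equation}
If $d_\Sigma(x,y)\geq\sqrt\ve$, this follows by comparison with $f$.
Otherwise we may assume, by continuity, that $x$ is regular. Let $\gamma$
be a unit speed shortest path from $x$ to $y$. Fix $i$, let $p_i'$ be
opposite to $p_i$ with respect to $x$, and set
$a=\hat\rho_{p_i}\circ\gamma$ and $b=\hat\rho_{p_i'}\circ\gamma$.
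By (A3), the right derivatives satisfy:
\begin{equation*}
a'(s)\leq a'(0)+C\sqrt\ve,\qquad b'(s)\leq b'(0)+C\sqrt\ve .
\end{equation*}
By Lemma \ref{directions} (i) and (A2), the angles that $\gamma$ makes
with shortest paths to $\hat p_i$ and $\widehat{p_i'}$ add up to
$\pi+O(\sqrt\ve)$. Hence $|a'+b'|\leq C\sqrt\ve$, and so:
\begin{equation*}
a'(s)=a'(0)+O(\sqrt\ve)=-\langle J_xv_{p_i},\gamma'(0)\rangle+O(\sqrt\ve).
\end{equation*}
The vectors $v_{p_i}$ are uniformly independent. Integrating in $s$ gives
$|\hat\Theta(y)-\hat\Theta(x)|\geq c\,d_\Sigma(x,y)$, which proves
(\ref{colip}).

By invariance of domain, $\Phi$ is open on the interior of $W$. It sends
$\hat o$ into $\Omega$ and $\partial W$ outside $\bar\Omega$, so its
image contains the connected set $\Omega$. We put
$\Psi=\Phi^{-1}|_\Omega$. The assertions involving $f$ follow from
$d(\Phi,f)\leq C\ve$.

\medskip

{\bf 2.} Fix $p$ with $d(p,o)=2r$. At almost every $x\in W$, the point
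$x$ is regular and $\hat\rho_p$ is differentiable, with $-\nabla\hat\rho_p$
the direction of a shortest path to $\hat p$. Lemma \ref{directions} (ii)
gives:
\begin{equation*}
\nabla\hat\rho_p(x)=J_x\nabla\rho_p(f(x))+O(\sqrt\ve).
\end{equation*}
We identify the tangent spaces at $f(x)$ and $\Phi(x)$ through $\Theta$,
at the cost of errors $O(\ve)$. The above formula for $p_1,\dots,p_n$
shows that $\mathrm d\Phi_x=J_x^{-1}+O(\sqrt\ve)$, which is
(\ref{Ebound}). The formula for $p$ then shows that
$|\nabla D_p|\leq C\sqrt\ve$. Finally, $\rho_p+D_p$ has gradient of unit
length in the metric $g+E$, so that:
\begin{equation*}
1=1+2\langle\nabla D_p,\nabla\rho_p\rangle-E(\nabla\rho_p,\nabla\rho_p)
+O(|\nabla D_p|^2+|E|^2).
\end{equation*}
Together with $|\hat\rho_p-\rho_p\circ f|\leq2\ve$, this proves
(\ref{eikonal}).
\end{proof}

\begin{corollary}\label{rays}
The ray transform on $\Omega$ satisfies $\|IE\|_{L^\infty}\leq C\ve$.
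Moreover, $\big||\Sigma|-|S|\big|\leq C\ve$.
\end{corollary}

\begin{proof}
The maximal geodesics of $\Omega$, extended backwards, meet
$\partial B(o,2r)$ transversally. They are therefore smoothly
parametrized by a point $p$ of this sphere and a direction at $p$. For
each $p$, we may integrate (\ref{eikonal}) along almost every such
geodesic. The first assertion follows by Fubini's theorem.

For small $r_1$ we can write
$g^{-1}=\sum_pc_p\nabla\rho_p\otimes\nabla\rho_p$ on $\bar\Omega$, with
$n(n+1)/2$ points $p\in\partial B(o,2r)$ and smooth functions $c_p$. Fix
$\varphi\in\mathcal C_c^\infty(B(o,r_1/4))$. Integrating by parts in
(\ref{eikonal}) gives $\int\varphi\tr E=O(\ve)$, and so:
\begin{equation*}
\int_{\Psi(\Omega)}\varphi\circ\Psi^{-1}
=\int_\Omega\varphi\big(1+\tfrac12\tr E+O(|E|^2)\big)
=\int_\Omega\varphi+O(\ve).
\end{equation*}
The function $\varphi\circ\Psi^{-1}$, extended by zero, differs from
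$\varphi\circ f$ by $O(\ve)$. Summing over a fixed partition of unity on
$S$, we get $(1+O(\ve))|\Sigma|=|S|+O(\ve)$.
\end{proof}

The last lemma of this section says that the ray transform controls the
pairing of $E$ with tensors of small divergence.

\begin{lemma}\label{tomo}
For symmetric tensor fields $E\in L^2(\Omega)$ and
$\sigma\in\mathcal C_c^\infty(B(o,r_1/2))$:
\begin{equation*}
\Big|\int_\Omega\langle E,\sigma\rangle\Big|\leq
C\|IE\|_{L^2}\|\sigma\|_{H^{1/2}}
+C\|E\|_{L^2}\big(\|\sigma\|_{H^{-1}}+\|\dv\sigma\|_{L^2}\big).
\end{equation*}
\end{lemma}

\begin{proof}
Extend $E$ by zero and apply (T) on $B(o,2r_1)$. Since $\Omega$ is
convex, this does not change $\|IE\|_{L^2}$. Let $\pi_\xi$ be the
orthogonal projection onto $V_\xi=\{a;\ a\xi=0\}$. The symbol
(\ref{symbol}) maps $V_\xi$ to itself and is positive definite there.
Hence there is an operator $Q$ of order $1$, with values supported in a
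fixed compact subset of $\Omega$, such that $I^*IQ$ has principal symbol
$\pi_\xi$ over a neighborhood of $\overline{B(o,r_1/2)}$. The map
$\mathrm{Id}-\pi_\xi$ factors through the surjection $a\mapsto a\xi$,
which up to a constant is the symbol of the divergence. Therefore:
\begin{equation*}
\sigma=I^*IQ\sigma+T_1\dv\sigma+T_2\sigma\qquad\mbox{in }\Omega,
\end{equation*}
with operators $T_1,T_2$ of order $-1$. We pair this identity with $E$.
It remains to note that
$\|IQ\sigma\|_{L^2}^2=\langle I^*IQ\sigma,Q\sigma\rangle\leq
C\|Q\sigma\|_{H^{-1/2}}^2\leq C\|\sigma\|_{H^{1/2}}^2$.
\end{proof}

\section{The lower bound}

\begin{theorem}\label{lower}
If $P$ has at most $N$ vertices, or at most $N$ facets, then
$\delta(P)\geq cN^{-5/(2n)}$.
\end{theorem}

\begin{proof}
The class of competitors grows with $N$, so it suffices to treat large
$N$. Put $w=c_0N^{-1/n}$, with $c_0$ to be fixed in Step 1. We shall show
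that every $\ve>2\delta(P)$ satisfies $\ve\geq cw^{5/2}$. We may assume
that $\ve\leq w^{5/2}$; in particular, $P$ has bounded diameter. Fix
$o\in S$ and let $\Psi,E$ be as in Lemma \ref{chart}.

\medskip

{\bf 1.} At a regular point $y\in\Sigma$, take orthonormal coordinates
centered at $y$, in which its facet lies in $\R^n\times\{0\}$ and $P$
lies above. Call $y$ \emph{good} if:
\begin{itemize}
\item[(a)] the facet contains a segment of length $w$ with endpoint $y$;
\item[(b)] $\Sigma$ contains the graph of a convex function
$B_{4w}\to[0,Mw^2]$.
\end{itemize}
We claim that the area of the remaining points is as small as we wish, if
$c_0$ is small, $M$ is large, and then $N$ is large.

If (a) fails, the facet of $y$ lies within distance $w$ of $y$. It then
has area at most $Cw^n$, and $y$ is within distance $w$ of a vertex.
A convex hypersurface has area at most $Cw^n$ in a ball of radius $w$.
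Under either hypothesis on $P$, condition (a) thus fails on area at most
$CNw^n=Cc_0^n$.

For (b), observe that each facet has slope at most $\sqrt n$ over one of
the coordinate hyperplanes. Up to a reflection, it then lies in the graph
of the convex function $\phi:U\to\R$ describing the lower boundary of $P$
over its projection $U$. There are $2(n+1)$ such functions to consider.
Define on $\R^n$ the convex Lipschitz function:
\begin{equation*}
\tilde\phi(x)=\min_{x'\in U}\big(\phi(x')+2\sqrt n\,|x-x'|\big).
\end{equation*}
It equals $\phi$ under the facets in question. Also, if $\tilde\phi$ has
a subgradient of norm less than $2\sqrt n$ at $x$, the minimum is
attained at $x'=x$, so that $x\in U$ and $\tilde\phi(x)=\phi(x)$.

Let $b(x)\geq0$ be the mean of $\tilde\phi-\tilde\phi(x)$ over
$x+B_{40w}$. The positive measure $\Delta\tilde\phi$ has bounded mass
on the unit neighborhood of $U$, whence $\int_Ub\leq Cw^2$. Thus
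$b\leq M_0w^2$ outside a subset of $U$ of measure $C/M_0$. Suppose that
$b(x)\leq M_0w^2$ and that $x$ lies under a regular point $y$ of one of
our facets. The difference between $\tilde\phi$ and its tangent plane at
$x$ is convex and nonnegative, with mean $b(x)$ over $x+B_{40w}$. It is
therefore at most $CM_0w^2$ on $x+B_{20w}$, and has slope at most $CM_0w$
on $x+B_{10w}$. For small $w$, it follows that $\tilde\phi=\phi$ on
$x+B_{10w}$. Writing this piece of $\Sigma$ as a graph over the plane of
the facet, we obtain (b) with $M=CM_0$. This proves the claim.

Fix $c_0$ and $M$ so that $\Psi(z)$ is good for at least half of the
points $z\in B(o,r_1/4)$, by area. Let $z_1,\dots,z_k$ be a maximal
$10w$-separated set of such points. Then $k\geq cw^{-n}$.

\medskip

{\bf 2.} We now choose test tensors. In normal coordinates at $z\in S$:
\begin{equation*}
g(wx)=\mathrm{Id}+w^2q(x)+O(w^3),\qquad x\in B_2,
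\end{equation*}
where $q$ is a matrix of quadratic polynomials, determined by the
curvature tensor at $z$. Consider all pairs $(m,q)$ in which $q$ arises
in this way from some point and orthonormal frame, and $m:B_4\to[0,M]$ is
convex and vanishes on a unit segment starting at $0$. They form a compact
set, with locally uniform convergence for $m$.

We claim that for each pair there is a symmetric field
$\sigma\in\mathcal C_c^\infty(B_2)$, with zero Euclidean divergence,
such that:
\begin{equation*}
\mathcal A(m,q,\sigma):=
\int_{B_2}\langle\nabla m\otimes\nabla m-q,\sigma\rangle\neq0 .
\end{equation*}
Suppose not, and rotate so that the segment lies on the $x_1$ axis. Write
$x=(x',x'')$ with $x'\in\R^2$, and use the fields whose only nonzero
entries are:
\begin{equation*}
\sigma_{11}=\eta\,\partial_{22}\varphi,\qquad
\sigma_{22}=\eta\,\partial_{11}\varphi,\qquad
\sigma_{12}=\sigma_{21}=-\eta\,\partial_{12}\varphi .
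\end{equation*}
Here $\varphi=\varphi(x')$ is a test function on the disc of radius $2$,
and $\eta=\eta(x'')$ tends to the Dirac mass at $0$ (for $n=2$, take
$\eta=1$). Locally uniform convergence of convex functions implies
local $L^2$ convergence of their gradients, so we can pass to the plane
$x''=0$. There, with $m_0=m(\cdot,0)$:
\begin{equation*}
\partial_{22}(\partial_1m_0)^2+\partial_{11}(\partial_2m_0)^2
-2\partial_{12}(\partial_1m_0\,\partial_2m_0)=-2\mu ,
\end{equation*}
where $\mu$ is the Monge--Amp\`ere measure of $m_0$. This holds for
smooth functions, and for convex ones by approximation. On the same
plane, $q_{11}=-\frac\kappa3x_2^2$, $q_{22}=-\frac\kappa3x_1^2$ and
$q_{12}=\frac\kappa3x_1x_2$, where $\kappa>0$ is a sectional curvature of
$S$. Thus
$\partial_{22}q_{11}+\partial_{11}q_{22}-2\partial_{12}q_{12}=-2\kappa$,
and we conclude that $\mu=\kappa\dd x'$. Since $m_0$ vanishes on a
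segment, this contradicts (M).

The pairing $\mathcal A$ is continuous in $(m,q)$. By compactness, there
are finitely many divergence-free fields $\sigma^1,\dots,\sigma^l$ and
$c_1>0$ such that, for all our pairs:
\begin{equation}\label{signal}
\max_{j\leq l}|\mathcal A(m,q,\sigma^j)|\geq c_1 .
\end{equation}

\medskip

{\bf 3.} Fix $z=z_i$, and use the coordinates of Step 1 at $\Psi(z)$.
By (\ref{Ebound}), $\Psi$ is $(1+C\sqrt\ve)$-Lipschitz. The graph in (b)
is open in $\Sigma$, so by connectedness we may write:
\begin{equation*}
\Psi(\exp_z(wx))=\big(wF(x),\,w^2m(F(x))\big),\qquad x\in B_2 .
\end{equation*}
Here $m$ is as in Step 2, and $F$ is a bi-Lipschitz map of $B_2$ into
$B_3$ with $F(0)=0$. Denoting again by $E$ the matrix of the strain at
$\exp_z(wx)$, we have:
\begin{equation*}
(\nabla F)^t\nabla F+w^2\nabla(m\circ F)\otimes\nabla(m\circ F)
=\mathrm{Id}+w^2q+E+O(w^3).
\end{equation*}
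Thus $\nabla F$ is within $C(\sqrt\ve+w^2)$ of $O(n)$. Its determinant has
constant sign almost everywhere, because $F$ is bi-Lipschitz. By (R),
after an orthogonal change of the coordinates in the facet, the
displacement $\zeta=F-\mathrm{id}$ satisfies
$\|\nabla\zeta\|_{L^2}^2\leq C(\ve+w^4)$. Consequently:
\begin{equation}\label{linear}
\big\|E-2\sym\nabla\zeta
-w^2\big(\nabla(m\circ F)\otimes\nabla(m\circ F)-q\big)\big\|_{L^1(B_2)}
\leq C(\ve+w^3).
\end{equation}

Moreover, $\|\nabla(m\circ F)-\nabla m\|_{L^2(B_2)}\to0$ as $w\to0$,
uniformly in $P$ and $z$. Indeed, along any sequence with $w\to0$, we
have $F\to\mathrm{id}$ uniformly and in $W^{1,2}$, and along a
subsequence $m\to m_\infty$ locally uniformly. By convexity, both
$(\nabla m)\circ F$ and $\nabla m$ converge to $\nabla m_\infty$ almost
everywhere, and they are uniformly bounded.

The field $\sym\nabla\zeta$ is orthogonal to each $\sigma^j$. Since
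$\ve\leq w^{5/2}$, it follows from (\ref{signal}) and (\ref{linear}) that
for small $w$ there are an index $j(i)$ and a sign $s_i$ with:
\begin{equation}\label{local}
s_i\int_{B_2}\langle E,\sigma^{j(i)}\rangle\geq\tfrac12c_1w^2 .
\end{equation}

\medskip

{\bf 4.} Let $\sigma$ be the contravariant tensor field on $S$ whose
components at $\exp_{z_i}(wx)$, $x\in B_2$, in normal coordinates, are
$s_i\sigma^{j(i)}(x)$, and which vanishes elsewhere. In these coordinates
the volume density is $1+O(w^2)$ and the Christoffel symbols are $O(w)$.
Hence (\ref{Ebound}), (\ref{local}) and $k\geq cw^{-n}$ give:
\begin{equation*}
\int_\Omega\langle E,\sigma\rangle\geq cw^2,\qquad
\|\dv\sigma\|_{L^2}\leq Cw .
\end{equation*}
We have $\|\sigma\|_{L^2}\leq C$ and $\|\sigma\|_{H^1}\leq C/w$, so
$\|\sigma\|_{H^{1/2}}\leq Cw^{-1/2}$. Each $\sigma^j$ has mean zero, being
compactly supported and divergence-free. The Poincar\'e inequality on the
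disjoint balls $B(z_i,2w)$ therefore gives $\|\sigma\|_{H^{-1}}\leq Cw$.
Lemma \ref{tomo} and Corollary \ref{rays} now yield:
\begin{equation*}
cw^2\leq C\ve\,w^{-1/2}+C\sqrt\ve\,w\leq C\ve\,w^{-1/2}+Cw^{9/4}.
\end{equation*}
For small $w$ this implies $\ve\geq cw^{5/2}$, as required.
\end{proof}

\section{The upper bound}

We take random tangent planes of $S$ and move all of them inwards by the
same distance. Let $\omega_n$ be the volume of $B_1$, and put:
\begin{equation}\label{beta}
\beta=\frac{n+1}{2n}\,\Gamma\Big(1+\frac2n\Big)\,\omega_n^{-2/n}.
\end{equation}
For small $w>0$, let $\Y$ be a Poisson process on $S$ whose intensity is
$w^{-n}$ times the volume measure of the Riemannian metric $\Pi$. Writing
$x_w=x-\beta w^2\nu(x)$, we define:
\begin{equation}\label{Pw}
P_w=\bigcap_{y\in\Y}
\big\{X\in\R^{n+1};\ \langle X-y_w,\nu(y)\rangle\leq0\big\}.
\end{equation}

\begin{theorem}\label{upper}
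For small $w$, the following holds with probability at least $1/2$. The
set $P_w$ is a polytope with at most $Cw^{-n}$ vertices and facets, and
there is a homeomorphism $\Xi:S\to\Sigma=\partial P_w$ such that:
\begin{equation*}
|d_\Sigma(\Xi(x),\Xi(x'))-d(x,x')|\leq Cw^{5/2}\sqrt{\log(1/w)}
\qquad\mbox{for all }x,x'\in S .
\end{equation*}
\end{theorem}

Taking $w$ to be a large multiple of $N^{-1/n}$ gives the upper bound in
(\ref{main}) for large $N$. For the remaining $N\geq n+2$, use a fixed
simplex.

Let $L=\lceil\log(1/w)\rceil$, and let $US$ be the unit tangent bundle of
$S$. We need the following form of Bernstein's inequality, which is
proved in the Appendix.

\begin{lemma}\label{conc}
Let $Z=\sum_{j=1}^LZ_j$ be a sum of measurable random fields on $US$.
Assume that $Z_j(x,\tau)$ depends only on $\Y\cap B(x,Cjw)$, and that:
\begin{equation*}
|Z_j|\leq Cb_1j^2,\qquad \EE|Z_j|\leq Cb_2e^{-cj}.
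\end{equation*}
Let $\lambda$ be a deterministic signed measure on $US$, such that
$|\lambda|$ gives mass at most $Cs$ to the part of $US$ over any ball of
radius $s\geq w$. Then for each $k>0$ and small $w$, with probability at
least $1-w^k$:
\begin{equation*}
\Big|\int(Z-\EE Z)\dd\lambda\Big|\leq
C_k\big(\sqrt{b_1b_2wL}+b_1wL^5\big).
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{upper}]
In this proof we set:
\begin{equation*}
\ve=w^{5/2}\sqrt L,\qquad A=(wL)^{-1/2},\qquad\mbox{so that }\ w^2/A=\ve .
\end{equation*}

{\bf 1.} The points $x_w$ form the boundary of the inner parallel body
$K_w$, which is smooth and uniformly convex. The planes in (\ref{Pw}) are
tangent to it. If $\langle\nu(x),\nu(y)\rangle>0$, the ray
$x_w+t\nu(x)$ meets the plane of $y$ when $t$ equals:
\begin{equation*}
v_y(x)=\frac{\langle y_w-x_w,\nu(y)\rangle}{\langle\nu(x),\nu(y)\rangle}
\geq c\,d(x,y)^2 .
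\end{equation*}
Otherwise the ray stays in the half-space of $y$. For $d(x,y)<r$, put
$u_y=v_y-\beta w^2$ and:
\begin{equation*}
E_y(x,\tau)=\big(\mathrm du_y(\tau)\big)^2+2u_y(x)\Pi(\tau,\tau),
\qquad(x,\tau)\in US .
\end{equation*}
The map $x\mapsto x+u_y(x)\nu(x)$ parametrizes the plane of $y$ near
$y_w$, and it sends $\tau$ to a vector of squared length:
\begin{equation}\label{speed}
1+E_y(x,\tau)+u_y^2\,|\mathrm d\nu\,\tau|^2 .
\end{equation}
If $y=\exp_x\zeta$, Taylor's formula gives:
\begin{equation*}
v_y=\tfrac12\Pi(\zeta,\zeta)+O(|\zeta|^3+w^2|\zeta|^2),\qquad
\mathrm du_y(\tau)=-\Pi(\zeta,\tau)+O(|\zeta|^2+w^2|\zeta|).
\end{equation*}
In particular, $|E_y|\leq C_1(v_y+w^2)$. The first derivatives of $v_y$
and $E_y$ on $US$ are bounded by $C(\sqrt{v_y}+w)$.

Call the points of $\Y\cap B(x,r)$ the \emph{candidates} at $x$. To have
deterministic bounds, we add one more candidate $\infty$, with
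$v_\infty=L^2w^2$ and $E_\infty=0$. With $y$ ranging over the candidates,
define:
\begin{equation*}
v=\min_yv_y,\qquad E^-=\min_y\big(E_y+A(v_y-v)\big),\qquad
E^+=\max_y\big(E_y-A(v_y-v)\big).
\end{equation*}
A candidate is \emph{active} at $x$ if $v_y(x)=v(x)$. For every active
$y$ we have $E^-\leq E_y\leq E^+$. Comparison with an active candidate
shows that any $y$ realizing $E^-$ or $E^+$ satisfies:
\begin{equation}\label{tie}
v_y-v\leq4C_1(v+w^2)/A .
\end{equation}
Thus only candidates with $v_y\leq2L^2w^2$ matter, and $E^\pm$ are
Lipschitz on $US$ with constant $CALw$. Let $T(x)$ be the event that at
least two candidates satisfy (\ref{tie}) at $x$. Outside $T(x)$ there is
a single active candidate $y$, and $E^\pm=E_y$ over a neighborhood of $x$.

\medskip

{\bf 2.} We compute the mean of $E^\pm$. Fix $x$, give $T_xS$ the inner
product $\Pi$, and parametrize the points $y=\exp_x\zeta$ near $x$ by:
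\begin{equation*}
\xi=\zeta\,\big(2v_y(x)/\Pi(\zeta,\zeta)\big)^{1/2}.
\end{equation*}
Then $v_y(x)=\frac12|\xi|_\Pi^2$, the intensity of $\Y$ is
$w^{-n}(1+O(|\xi|+w^2))\dd\xi$, and:
\begin{equation}\label{Ey}
E_y(x,\tau)=\Pi(\xi,\tau)^2+\big(|\xi|_\Pi^2-2\beta w^2\big)\Pi(\tau,\tau)
+O\big((|\xi|+w)^3\big).
\end{equation}
Let $R(x)=\max\{1,\lceil\sqrt{v(x)}/w\rceil\}\in\{1,\dots,L\}$. The small
values $v_y(x)$, $y\in\Y$, form a Poisson process on the half-line, with
intensity comparable to $w^{-n}t^{n/2-1}\dd t$. Conditioning on its first
point, we obtain:
\begin{equation}\label{tails}
\PP(R=j)\leq Ce^{-cj^n},\qquad
\PP(\{R=j\}\cap T)\leq Ce^{-cj^n}/A .
\end{equation}
Indeed, when $R=j$, the interval allowed by (\ref{tie}) has intensity at
most $Cj^n/A$, since $n\geq2$. The candidate $\infty$ can satisfy
(\ref{tie}) only if $j\geq L/2$, and then the second bound follows from
the first with a smaller $c$.

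The candidate $\infty$ is active with probability at most $e^{-cL^2}$.
Otherwise the active point $\xi$ has, for $|\xi|_\Pi<\sqrt2Lw$, the
density:
\begin{equation*}
w^{-n}\exp\big(-\omega_n|\xi|_\Pi^n/w^n\big)
\Big(1+O\big(w(1+|\xi|/w)^{n+1}\big)\Big).
\end{equation*}
For the leading factor, the mean of $|\xi|_\Pi^2$ is
$w^2\Gamma(1+2/n)\omega_n^{-2/n}$. By rotation invariance, the mean of
$\Pi(\xi,\tau)^2$ is this number times $\Pi(\tau,\tau)/n$. The choice
(\ref{beta}) therefore makes the mean of the leading terms in (\ref{Ey})
vanish, for every $\tau$. The active $E_y$ thus has mean $O(w^3)$. It
differs from $E^\pm$ only on $T$, and there by at most $CR^2w^2$. Using
(\ref{tails}), we get:
\begin{equation}\label{mean}
|\EE E^\pm|\leq C(w^3+w^2/A)\leq C\ve .
\end{equation}

\medskip

{\bf 3.} We smooth $E^\pm$ on a negligible scale. Fix smooth vector fields
$V_1,\dots,V_l$ spanning every tangent space of $US$, and let $\phi_t$ be
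the time one flow of $\sum t_iV_i$. Average over $t\in\R^l$ with a
standard mollifier $\chi$ supported in $|t|\leq w^{10}$, and put:
\begin{equation*}
Y^\pm=\int\big(E^\pm-\EE E^\pm\big)\circ\phi_t\;\chi(t)\dd t .
\end{equation*}
Since $t\mapsto\phi_t(x,\tau)$ is a submersion for small $t$, the fields
$Y^\pm$ are smooth, with $\mathcal C^2$ norms bounded by a fixed power of
$1/w$. By (\ref{mean}), every active candidate satisfies:
\begin{equation}\label{sandwich}
Y^--C\ve\leq E_y\leq Y^++C\ve .
\end{equation}
For $\theta\in US$, let $\gamma_\theta$ be the geodesic with initial
velocity $\theta$, and set:
\begin{equation*}
G^\pm(\theta,\rho)=\int_0^\rho Y^\pm(\gamma_\theta(s),\gamma_\theta'(s))\dd s,
\qquad0\leq\rho\leq2r .
\end{equation*}
We claim that, with probability tending to $1$, for all $(\theta,\rho)$:
\begin{equation}\label{G}
|G^\pm|\leq C\ve,\qquad|\nabla_\theta G^-|\leq C\sqrt\ve .
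\end{equation}

Fix $(\theta,\rho)$. The number $G^\pm$ is the integral of
$E^\pm-\EE E^\pm$ against a measure of the kind allowed in Lemma
\ref{conc}. Each component of $\nabla_\theta G^-$ is a sum of such
integrals of $V_iE^--\EE V_iE^-$. The measures are absolutely continuous,
so we may set $V_iE^-=0$ where $E^-$ is not differentiable.

Split each of these fields by the events $\{R(x)=j\}$. By (\ref{tie}),
the $j$-th part depends only on $\Y\cap B(x,Cjw)$. On $\{R=j\}$ we have:
\begin{equation*}
|E^\pm|\leq Cj^2w^2,\qquad|V_iE^-|\leq Cjw\,(1+A\mathbf 1_T).
\end{equation*}
In view of (\ref{tails}), Lemma \ref{conc} applies to $E^\pm$ with
$b_1=b_2=w^2$, and to $V_iE^-$ with $b_1=Aw$ and $b_2=w$. Up to the factor
$C_k$, the respective bounds are:
\begin{equation*}
w^{5/2}\sqrt L+w^3L^5\leq C\ve,\qquad
\sqrt{Aw^3L}+Aw^2L^5\leq C\sqrt\ve .
\end{equation*}
Because of the $\mathcal C^2$ bound on $Y^\pm$, it suffices to verify
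(\ref{G}) on a net of pairs $(\theta,\rho)$ whose size is a fixed power of
$1/w$. A union bound, with $k$ large, proves the claim.

\medskip

{\bf 4.} With probability tending to $1$, every ball of radius $cLw$ in
$S$ meets $\Y$, and the candidate $\infty$ is nowhere active. The outer
normal rays of $K_w$ fill its complement, and the ray from $x_w$ then
leaves $P_w$ at $t=v(x)$. Hence $P_w$ is a polytope, and:
\begin{equation*}
\Xi(x)=x_w+v(x)\nu(x)
\end{equation*}
is a bi-Lipschitz homeomorphism of $S$ onto $\Sigma$.

The number of facets is at most $\#\Y$, which has mean $Cw^{-n}$. Each
vertex is the unique common point $x_w+t\nu(x)$, with $t\leq L^2w^2$, of
the planes of some $y_0,\dots,y_n\in\Y$. The diameter $\Delta$ of this
tuple is at most $C\sqrt t$. No point of $\Y$ lies in $\{y;\ v_y(x)<t\}$,
a set of intensity at least $c(\Delta/w)^n$. By the Mecke formula
\cite[Theorem 4.4]{LP}, the expected number of such tuples is at most:
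\begin{equation*}
Cw^{-n(n+1)}\int_{S^{n+1}}e^{-c(\Delta/w)^n}\dd y_0\cdots\dd y_n
\leq Cw^{-n}.
\end{equation*}
By Markov's inequality, the asserted counts, the covering property and
(\ref{G}) all hold with probability at least $1/2$. We fix such a
realization of $\Y$.

\medskip

{\bf 5.} Let $\gamma$ be a unit speed Lipschitz curve in $S$. For almost
every $s$, the derivative of $v\circ\gamma$ equals that of
$v_y\circ\gamma$ for an active $y$. By (\ref{speed}):
\begin{equation}\label{speed2}
|(\Xi\circ\gamma)'|=1+\tfrac12E_y(\gamma,\gamma')+O(L^4w^4).
\end{equation}
Take for $\gamma$ a shortest path from $x$ to $x'$, and cut it into a
bounded number of arcs of length at most $2r$. Then (\ref{sandwich}) and
(\ref{G}) give $d_\Sigma(\Xi(x),\Xi(x'))\leq d(x,x')+C\ve$.

For the opposite inequality, we cut a shortest path in $\Sigma$ into a
bounded number of arcs, and so reduce to the case
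$d_\Sigma(\Xi(x),\Xi(x'))\leq r/4$. Let $\gamma$ be the preimage of such
an arc, with unit speed. Its length is at most $r/2$. Extend the shortest
geodesic of $S$ from $x$ to $x'$ backwards by the length $r$, to a point
$p$. Then $\rho_p(x')-\rho_p(x)=d(x,x')$, and $\gamma$ stays in the
annulus $r/2\leq\rho_p\leq3r/2$. On this annulus, put
$\tau=\nabla\rho_p$ and:
\begin{equation*}
D(\exp_p(\rho\theta))=\tfrac12G^-(\theta,\rho).
\end{equation*}
By (\ref{G}) and $|Y^-|\leq CL^2w^2\leq C\sqrt\ve$, we have:
\begin{equation*}
|D|\leq C\ve,\qquad|\nabla D|\leq C\sqrt\ve,\qquad
\langle\nabla D,\tau\rangle=\tfrac12Y^-(\cdot,\tau).
\end{equation*}
Write $a=|\gamma'-\tau|$, so that $(\rho_p\circ\gamma)'=1-a^2/2$.
By (\ref{sandwich}):
\begin{equation*}
\tfrac12E_y(\gamma,\gamma')\geq\tfrac12Y^-(\gamma,\tau)-C\ve-CL^2w^2a
\geq(D\circ\gamma)'-C\ve-C\sqrt\ve\,a .
\end{equation*}
Together with (\ref{speed2}), this yields:
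\begin{equation*}
|(\Xi\circ\gamma)'|-\big((\rho_p+D)\circ\gamma\big)'
\geq\tfrac12a^2-C\sqrt\ve\,a-C\ve\geq-C\ve .
\end{equation*}
Integrating, we obtain $d_\Sigma(\Xi(x),\Xi(x'))\geq d(x,x')-C\ve$, and
the theorem follows.
\end{proof}

\section{Discussion of inscribed and circumscribed polytopes}

The facets of $P_w$ cut into $K$, while other parts of $P_w$ protrude
from it. Any improvement on the classical rate must share this feature.

\begin{theorem}\label{onesided}
Let $P$ have at most $N$ vertices, or at most $N$ facets. If
$P\subset K$ or $P\supset K$, then $\delta(P)\geq cN^{-2/n}$.
\end{theorem}

\begin{proof}
We may assume that $N$ is large and $\delta(P)$ is small. Corollary
\ref{rays} then gives $\big||\Sigma|-|S|\big|\leq C\delta(P)$. Let $V$
denote the mixed volume, $B$ the unit ball of $\R^{n+1}$, and $h_P,h_K$
the support functions. We have $|S|=(n+1)V(K,\dots,K,B)$, and likewise
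for $P$. Under either inclusion, the monotonicity of mixed volumes
implies:
\begin{equation*}
\begin{split}
\big||\Sigma|-|S|\big|
&\geq(n+1)\big|V(P,K,\dots,K,B)-V(K,K,\dots,K,B)\big|\\
&\geq c\,\|h_P-h_K\|_{L^1(\partial B)}.
\end{split}
\end{equation*}
The last step uses that $h_P-h_K$ has one sign, and that the area measure
of $K$ of order $n-1$ has a positive continuous density. By the results
of B\"or\"oczky \cite{Bo}, $\|h_P-h_K\|_{L^1}\geq cN^{-2/n}$ for large
$N$, whenever $K$ is smooth and $P$ has at most $N$ faces of some given
dimension.
\end{proof}

By the results of \cite{D, BI} recalled in the Introduction, the order in
Theorem \ref{onesided} is attained.

\section{Two examples}

\subsection{The round sphere}
Let $S$ be the unit sphere in $\R^3$, and let $\Y$ have $N$ points on
average. Then $w^2=4\pi/N$ and $\beta=3/(4\pi)$. The polytope $P_w$ is cut
out by uniformly distributed random tangent planes of the sphere of radius
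$1-3/N$. With probability at least $1/2$, it reproduces all distances of
the unit sphere within $CN^{-5/4}\sqrt{\log N}$. The parallel planes
tangent to $S$ itself give an error of at least $c/\#\Y$, by Theorem
\ref{onesided}.

\subsection{Failure of Lipschitz stability}
Every congruent copy of the polytope in Theorem \ref{upper} is at
Hausdorff distance at least $cw^2$ from $K$, by the bound from \cite{Bo}
used above. Suppose that the Hausdorff distance from $K$, minimized over
congruent copies of $P$, is at most $C\delta(P)^\alpha$ for all polytopes
with small $\delta(P)$. Letting $w\to0$ shows that $\alpha\leq4/5$. In
particular, such an estimate is never Lipschitz. This includes the case
$n\geq3$, where $S$ is even locally rigid among smooth hypersurfaces.

\section{Appendix: a proof of Lemma \ref{conc}}

{\bf 1.} Fix $j\leq L$. Partition $S$ into the Voronoi cells of a maximal
$jw$-separated set. For a cell $Q$, let $\xi_Q$ be the integral of $Z_j$
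against $\lambda$ over the part of $US$ above $Q$. The cells can be split
into a bounded number of classes, so that within each class their
$Cjw$-neighborhoods are disjoint. The variables $\xi_Q$ in one class are
then independent. The hypotheses give $|\xi_Q|\leq Cb_1j^3w$ and
$|\lambda|(US)\leq C$, whence:
\begin{equation*}
\sum_Q\EE\xi_Q^2\leq Cb_1j^3w\sum_Q\EE|\xi_Q|\leq Cb_1b_2\,wj^3e^{-cj}.
\end{equation*}

\medskip

{\bf 2.} By Bernstein's inequality, a sum of independent centered
variables, each bounded by $b$ and with total variance $s^2$, exceeds
$C(s\sqrt t+bt)$ in absolute value with probability at most $2e^{-t}$.
We apply it to each class, with $t=(k+1)L$. Outside an event of
probability $Cw^{k+1}$, we obtain:
\begin{equation*}
\Big|\int(Z_j-\EE Z_j)\dd\lambda\Big|\leq
C_k\big(j^{3/2}e^{-cj/2}\sqrt{b_1b_2wL}+b_1j^3wL\big).
\end{equation*}
Summing over $j\leq L$ proves the lemma, since $CLw^{k+1}\leq w^k$ for
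small $w$. \qed

\end{document}
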